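\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}

\title[Complete invariants beyond the parabolic case]{Recognizing a germ with an indifferent fixed point:\\ complete invariants beyond the parabolic case}
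\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The analytic class of a parabolic germ of $(\C,0)$ is described by the \'Ecalle--Voronin moduli, which can be read from a single orbit. We study whether other germs with an indifferent fixed point can be recognized from invariants at all. For a given rotation number, analytic conjugacy has a complete Borel system of numerical invariants, or of moduli defined up to the action of a Polish group, if and only if the rotation number is rational or Brjuno. The same holds for topological conjugacy. Under the weaker condition $\sum q_n^{-1}\log\log q_{n+1}<\infty$ we nevertheless classify all nonlinearizable germs analytically: each carries a countable list of horn germs, and two germs are conjugate if and only if their lists meet. If $q_n^{-1}\log\log q_{n+1}$ is unbounded, no classification by lists exists. Both obstructions also occur for parabolic germs in two variables.
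\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

\subsection{Motivation}
A holomorphic germ of $(\C,0)$ with an indifferent fixed point has the form
\begin{equation}\label{germ}
f(z)=e^{2\pi i\alpha}z+a_2z^2+a_3z^3+\ldots,\qquad \alpha\in\R.
\end{equation}
For $\alpha=0$, Resman \cite{R1} matched the formal classes with three quantities read from the $\varepsilon$-neighborhoods of one orbit: the box dimension, the directed Minkowski content and the directed residual content. She asked whether the analytic class can be recognized in a similar way. The question was studied in \cite{R2}, and Klime\v s, Marde\v si\'c, Radunovi\'c and Resman \cite{KMRR} recovered the \'Ecalle--Voronin moduli from one orbit.

Such a program needs a complete system of invariants to read. This leads to the following problem.

\begin{problem}
For which $\alpha$ is there a system of quantities that takes the same values on two germs \eqref{germ} exactly when they are conjugate?
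\end{problem}

Such a system exists for rational $\alpha$, by the theorem of \'Ecalle \cite{Eca} and Voronin \cite{Vor}. It exists for Brjuno numbers, since all germs are then linearizable \cite{Brj}. For every other $\alpha$, Yoccoz \cite{Yoc} constructed nonlinearizable germs and showed that there are uncountably many analytic classes. P\'erez-Marco \cite{PM1} determined when all nonlinearizable germs have small periodic orbits. We know of no classification, analytic or topological, for any of these $\alpha$.

We show that the classical cases are the only ones. For all other $\alpha$ no such system can be defined by Borel operations, whether it consists of fractal properties of orbits or of functional moduli. A second question then arises.

\begin{problem}
When there is no complete system of invariants, can conjugacy be decided from weaker data?
\end{problem}

The answer depends on the arithmetic of $\alpha$. Under P\'erez-Marco's condition, analytic conjugacy is decided by comparing two countable lists of analogues of the \'Ecalle--Voronin horn maps. For generic $\alpha$, no lists of any kind will do.

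Impossibility theorems in this Borel sense are known in ergodic theory \cite{FRW} and for complex manifolds \cite{HK}. Our gluing construction is a version of the sector renormalization of Douady, Ghys and Yoccoz, and of the inverse operation used in \cite{Yoc,PM1}. We make it a contraction, so that the data at all levels can be varied independently. Horn germs are modelled on the perturbed Fatou coordinates of Douady, Lavaurs and Shishikura \cite{Shi}; the new point is that every nonlinearizable germ has one. Lemma~\ref{family} adapts the approximation by conjugation used in \cite{PM2,Che}, and Proposition~\ref{baire} is a form of Hjorth's turbulence argument \cite{Hjo}.

\subsection{Definitions and notations}
Let $\cG_\alpha$ be the set of germs \eqref{germ}, with the Borel structure given by the Taylor coefficients. Put $R_\theta(z)=e^{2\pi i\theta}z$. Germs $f,g$ are \emph{analytically} (\emph{topologically}) \emph{conjugate} if $h\circ f=g\circ h$ for a germ $h$ of biholomorphism (homeomorphism) of $(\C,0)$.

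For irrational $\alpha$, let $p_n/q_n$ be the convergents, and put $\alpha_0=\{\alpha\}$, $\alpha_{n+1}=\{1/\alpha_n\}$, $\beta_n=\alpha_0\cdots\alpha_n$, $\beta_{-1}=1$. Then $\alpha_n\alpha_{n+1}<1/2$, $\beta_{n-1}\le1/q_n$ and $1/\alpha_n<q_{n+1}+1$. We use three conditions:
\[
\text{(B)}\ \sum_n\frac{\log q_{n+1}}{q_n}<\infty,\qquad
\text{(P)}\ \sum_{n\ge2}\frac{\log\log q_{n+1}}{q_n}<\infty,
\]
\[
\text{(L)}\ \limsup_{n\to\infty}\frac{\log\log q_{n+1}}{q_n}=\infty.
\]
Brjuno's condition (B) is equivalent to $\sum\beta_{n-1}\log(1/\alpha_n)<\infty$, see \cite{MMY}. Condition (P) is strictly weaker; it allows $q_{n+1}\approx e^{q_n}$. Condition (L) holds on a dense $G_\delta$ set.

\begin{definition}\label{class}
An equivalence relation $\sim$ on a standard Borel space $X$ is
\begin{itemize}
\item[(i)] \emph{classified by numbers} if there is a Borel map $I:X\to\R^\N$ such that $f\sim g$ if and only if $I(f)=I(g)$;
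\item[(ii)] \emph{classified by moduli} if there are a Borel action of a Polish group on a standard Borel space $Y$ and a Borel map $I:X\to Y$ such that $f\sim g$ if and only if $I(f)$ and $I(g)$ lie in one orbit;
\item[(iii)] \emph{classified by lists} if there are Borel maps $I_k:X\to\R^\N$, $k\in\N$, such that $f\sim g$ if and only if $I_k(f)=I_l(g)$ for some $k,l$.
\end{itemize}
\end{definition}

Clearly (i) implies (ii) and (iii). Box dimensions, Minkowski contents and coefficients of asymptotic developments, computed for an orbit chosen in a Borel way, are invariants of type (i). The \'Ecalle--Voronin moduli are of type (ii). The whole germ at $\varepsilon=0$ of a continuous function, such as the directed area, is of type (iii): let $I_k$ record $k$ and the values at the rational points of $(0,1/k)$.

We use the following two theorems.

\begin{proposition}[Kechris--Louveau, Theorem 4.2 in \cite{KL}]\label{KL}
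On a countable product of Cantor sets, the relation ``$x_k=\tilde x_k$ for all large $k$'' is not classified by moduli.
\end{proposition}

\begin{proposition}[P\'erez-Marco \cite{PM1}]\label{PM}
If $\alpha$ satisfies \emph{(P)} and $f\in\cG_\alpha$ is not linearizable, then every punctured neighborhood of $0$ contains a whole periodic orbit of $f$.
\end{proposition}

Let $\cB$ be the Banach space of functions $u$ that are holomorphic in the unit disc $\D$, continuous on $\overline\D$, and vanish at $0$. For $\ell\in\R$ put
\[
f_{\ell,u}(z)=z\,e^{2\pi i(\ell+u(z))}.
\]
Its \emph{lift} under $z=e^{2\pi iW}$ is $G(W)=W+\ell+u(e^{2\pi iW})$. The \emph{height} of $z$ is $\hgt(z)=\frac1{2\pi}\log\frac1{|z|}=\im W$. A \emph{cycle} of $f_{\ell,u}$ is a periodic orbit contained in $\D\setminus\{0\}$. A periodic orbit has \emph{angle} $\theta$ if its first return germ is analytically conjugate to $R_\theta$ or $R_{-\theta}$. The letters $C,c$ denote positive absolute constants.

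\section{Main results}\label{sec2}

The first theorem answers Problem 1.

\begin{theorem}[Complete invariants and the Brjuno condition]\label{thm1}
Let $\sim$ be analytic conjugacy, or topological conjugacy, on $\cG_\alpha$. The following are equivalent:
\begin{itemize}
\item[(i)] $\alpha$ is rational or satisfies \emph{(B)};
\item[(ii)] $\sim$ is classified by numbers;
\item[(iii)] $\sim$ is classified by moduli.
\end{itemize}
If \emph{(i)} fails, no equivalence relation between analytic and topological conjugacy is classified by moduli.
\end{theorem}

For Problem 2, we attach to each $f\in\cG_\alpha$ with irrational $\alpha$ a countable set $\cH(f)$ of pairs $(n,[\varphi])$. Here $\varphi\in\cG_{\alpha_{n+1}}$ is a \emph{horn germ}, and $[\varphi]$ is its class under \emph{linear} changes of variable. Roughly, $\varphi$ is the return map of an $n$-th renormalization of $f$, written in the Fatou coordinate of a doubly infinite strip. The exact definition is in Subsection~\ref{sec42}.

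\begin{theorem}[Analytic classification of nonlinearizable germs]\label{thm2}
Let $\alpha$ satisfy \emph{(P)}, and let $f,g\in\cG_\alpha$ be nonlinearizable. Then $\cH(f)$ and $\cH(g)$ are nonempty, and
\[
f\text{ and }g\text{ are analytically conjugate}\iff\cH(f)\cap\cH(g)\neq\emptyset.
\]
Analytic conjugacy on $\cG_\alpha$ is classified by lists.
\end{theorem}

The list $\cH(f)$ is not itself an invariant of $f$. By Theorem~\ref{thm1}, it cannot be reduced to a single modulus when (B) fails. An arithmetic condition is also necessary.

\begin{theorem}[Failure of classification by lists]\label{thm3}
If $\alpha$ satisfies \emph{(L)}, analytic conjugacy on $\cG_\alpha$ is not classified by lists.
\end{theorem}

It follows that the \'Ecalle--Voronin theorem has no general analogue for parabolic germs in two variables.

\begin{theorem}[Parabolic germs and saddles in dimension two]\label{thm4}
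For irrational $\gamma<0$, consider
\begin{itemize}
\item[(i)] analytic conjugacy of the germs of $(\C^2,0)$ of the form
\[
F(x,y)=(x+x^2,\ y+\gamma xy)+O(\|(x,y)\|^3);
\]
\item[(ii)] analytic orbital equivalence of the germs of holomorphic vector fields with linear part $x\partial_x+\gamma y\partial_y$.
\end{itemize}
If $\gamma$ does not satisfy \emph{(B)}, neither relation is classified by moduli. If $\gamma$ satisfies \emph{(L)}, neither is classified by lists.
\end{theorem}

We end this section with the construction behind Theorem~\ref{thm1}.

\begin{theorem}[A family of germs coded by tails]\label{thm5}
Let $\alpha$ be irrational and fail \emph{(B)}. There are Cantor sets $\Theta_k$, $k\in\N$, and a continuous family $f^x\in\cG_\alpha$, $x\in\prod\Theta_k$, of maps univalent on $\D$, such that the following are equivalent:
\begin{itemize}
\item[(i)] $x_k=\tilde x_k$ for all large $k$;
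\item[(ii)] $f^x$ and $f^{\tilde x}$ are analytically conjugate;
\item[(iii)] $f^x$ and $f^{\tilde x}$ are topologically conjugate.
\end{itemize}
\end{theorem}

\section{Proof of Theorem~\ref{thm5}}\label{sec3}

The proof has three steps. The first two are used again for Theorem~\ref{thm2}.

\emph{Step 1.} Lemma~\ref{dual} relates germs with rotation numbers $\ell$ and $1/\ell$.

\emph{Step 2.} Lemmas~\ref{glue} to \ref{cycles} realize this relation by a gluing with uniform bounds. For $\ell>1$ the gluing creates a fixed point whose angle is a free parameter.

\emph{Step 3.} We compose infinitely many gluings. When (B) fails, infinitely many of these fixed points give cycles tending to $0$.

\medskip
A \emph{cone} is a set $\{\im W>y+b|\re W|\}$ with $b>0$.

\begin{lemma}[Dual germs]\label{dual}
Let $G$ be a lift of a germ $g$, with $G(W)-W\to\ell>0$ as $\im W\to+\infty$. Let $\Lambda$ be holomorphic and injective on a cone, with $\Lambda\circ G=\Lambda+1$. Then $F(W)=\Lambda(\Lambda^{-1}(W)+1)$ is a lift of a germ $f\in\cG_{1/\ell}$, which we call \emph{dual} to $g$.

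If $f,\tilde f$ are dual to $g,\tilde g$, with the same $\ell$, then $f,\tilde f$ are analytically conjugate if and only if $g,\tilde g$ are.
\end{lemma}

\begin{proof}
As $W\to\infty$ in a narrower cone, $\Lambda$ is univalent on arbitrarily large discs around $W$. By Koebe's theorem, $\Lambda(W+v)-\Lambda(W)=\Lambda'(W)v(1+o(1))$ for bounded $v$. Taking $v=G(W)-W$ gives $\Lambda'\to1/\ell$. So $\Lambda^{-1}$ is defined on a cone, and $F(W)-W\to1/\ell$. Since $G$ commutes with the unit translation, so does $F$. Hence $F$ is a lift of a germ in $\cG_{1/\ell}$. Also $\Lambda^{-1}\circ F=\Lambda^{-1}+1$, so duality is symmetric.

A conjugacy from $g$ to $\tilde g$ lifts to a map $H(W)=W+\mathrm{const}+o(1)$ that commutes with the unit translation. The lifts $H\circ G$ and $\tilde G\circ H$ have the same asymptotics, so they are equal. The map $K=\tilde\Lambda\circ H\circ\Lambda^{-1}$ is defined on a cone, commutes with the unit translation, and satisfies $K'\to1$ and $K\circ F=\tilde F\circ K$. It descends to a conjugacy from $f$ to $\tilde f$. The converse follows by symmetry.
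\end{proof}

We now describe the gluing. Fix a small absolute constant $\eta\le1/100$, and a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\ell>0$ be irrational and $\ell_*=\min(1,\ell)$. Let $u\in\cB$ and $s\in\C$ satisfy $\|u\|,|s|<\eta\ell_*$. Put $g=f_{\ell,u}$ and
\[
d(W)=\chi(\im W)\,u(e^{2\pi iW})+(1-\chi(\im W))\,s,\qquad T(W)=W+\ell+d(W).
\]
We have $|d|<\eta\ell_*$ and $|Dd|\le C\eta\ell_*$. On $\im W\geq2$, both bounds improve by a factor $e^{-2\pi\im W}$. So $T$ is a diffeomorphism of $\C$ commuting with the unit translation. It is the lift of $g$ on $\im W\ge2$, and the translation by $\ell+s$ on $\im W\le1$.

On $S=\{0\le\re W\le\ell\}$ define
\begin{equation}\label{Phi}
\Phi(W)=W+\max\{0,\,1+2(\re W-\ell)/\ell_*\}\;d(W-\ell).
\end{equation}
Then $|D\Phi-I|\le C\eta$. Thus $\Phi$ is a $2$-quasiconformal map of $S$ onto the closed region $\Delta$ between $i\R$ and $T(i\R)$. Extend it to a homeomorphism of $\C$ by $\Phi(W+\ell)=T(\Phi(W))$.

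Transport the Beltrami coefficient of $\Phi|_S$ to $\C^*$ by $\zeta=e^{2\pi iW/\ell}$. Let $\psi$ be the quasiconformal map of the sphere with this coefficient that fixes $0,1,\infty$. Define $L:\C\to\C^*$ and $\hat f$ by
\[
L(\Phi(W))=\psi(e^{2\pi iW/\ell}),\qquad \hat f(L(W))=L(W+1).
\]
The fibers of the covering $L$ are the $T$-orbits. Hence $\hat f$ is well defined, and it extends to a homeomorphism of the sphere fixing $0$ and $\infty$. Finally, for a constant $A\ge2$, put
\[
M(w)=\begin{cases}\rho w/(1-w),\ \text{ where }\rho=A/\sqrt\ell,&\text{if }\ell>1,\\ e^{A/\ell}w,&\text{if }\ell<1,\end{cases}
\]
and let $\Pi=M\circ L$ and $f=M\circ\hat f\circ M^{-1}$. Let $Q=\{|\re W|\le5,\ |\im W|\le5\}$.

\begin{lemma}[Gluing]\label{glue}
The map $\hat f$ is holomorphic outside $L(Q)$, and its germ at $0$ is dual to $g$. For a suitable absolute constant $A$, the disc $|z|<2$ does not meet $\Pi(Q)$, the map $f$ is univalent on this disc, and
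\[
f|_\D=f_{1/\ell,v},\qquad v\in\cB,\quad\|v\|\le\eta/20.
\]
\end{lemma}

\begin{proof}
By construction, $L$ is holomorphic in the interior of $\Delta$. Any point $W$ is brought into $\Delta$ by at most $2+2\dist(W,S)/\ell$ steps of $T^{\pm1}$. These steps move it by a multiple of $\ell$, up to an error at most
\begin{equation}\label{drift}
\eta\,(2+2\dist(W,S)).
\end{equation}
We have $L\circ T=L$, and a continuous function that is holomorphic on both sides of a smooth curve is holomorphic. Therefore $L$ is also holomorphic on
\[
\cR=\{|\im W|>3+\tfrac12\dist(W,S)\}.
\]

Let $W\in\Delta$ and $L(W)\notin L(Q)$. If $|\im W|>4$, then $W,W+1\in\cR$. Otherwise $W\notin Q$ and $T^{-1}W\notin Q$ force $5<\re W<\ell-4$, so $W$ and $W+1$ are interior to $\Delta$. In both cases $\hat f$ is holomorphic at $L(W)$. The points $0$ and $\infty$ are removable. The homeomorphism $\Lambda=\frac1{2\pi i}\log L$ of $\C$ satisfies $\Lambda\circ T=\Lambda+1$ and is holomorphic on a cone. This proves the duality.

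By \eqref{drift}, $\Phi^{-1}(Q)\subset\{|W|\le10\}$. Normalized $2$-quasiconformal maps satisfy $|\psi(\zeta)|\ge c\min(1,|\zeta|)^2$, and they are uniformly $\frac12$-H\"older on bounded sets \cite{Ahl}. So for $w\in L(Q)$,
\[
|w|\ge c,\quad|w-1|\le C/\sqrt\ell\quad\text{if }\ell>1,\qquad |w|\ge e^{-C/\ell}\quad\text{if }\ell<1.
\]
Given $R\geq 2$, we can thus choose $A$, independent of $\ell$, so that $|\Pi|\ge R$ on $Q$. For $\ell>1$ the only pole of $f$ is $\Pi(-1)\in\Pi(Q)$, and for $\ell<1$ it is $\infty$. Hence $f$ is univalent on $|z|<R$. By Koebe's theorem $f(z)=e^{2\pi i/\ell}z(1+O(1/R))$ on $\D$, and we take $R$ large.
\end{proof}

We write $v=\cI_\ell(u,s)$.

\begin{lemma}[Contraction]\label{contr}
Both $\cI_\ell(u,s)$ and $L$ depend continuously on $(u,s)$. If $\ell>1$, then on the set $\|u\|,|s|\le\eta/2$,
\[
\|\cI_\ell(u,s)-\cI_\ell(\tilde u,\tilde s)\|\le\tfrac1{10}\max\{\|u-\tilde u\|,\,|s-\tilde s|\}.
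\]
\end{lemma}

\begin{proof}
The Beltrami coefficient depends holomorphically on $(u,s)$. By the Ahlfors--Bers theorem \cite{Ahl}, so does $\psi(\zeta)$, and $\psi$, $L$, $f$ vary continuously. Let $(u,s)$ move along a complex line with parameter $\lambda$.

We use the following consequence of the theorems of Morera and of identity. Suppose a continuous function of $(\lambda,W)$ is holomorphic in $W$ on a connected open set, and holomorphic in $\lambda$ for $W$ in a nonempty open subset. Then it is jointly holomorphic.

On $0<\re W<\ell/2$ we have $\Phi=\id$, so $L(W)$ is holomorphic in $\lambda$ there. Hence $L$ is jointly holomorphic on the upper component of $\cR$. It follows that $f(z)=\Pi(\Pi^{-1}(z)+1)$ is jointly holomorphic for $z$ in a small open set, locally in $\lambda$, and then for all $|z|<2$. Thus $v(z)$ is holomorphic in $\lambda$ and bounded by $\eta/20$. Cauchy's estimate gives the continuity of $\cI_\ell$ and the stated inequality.
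\end{proof}

\begin{lemma}[Correspondence of cycles]\label{cycles}
There is an absolute constant $C_0>5$ with the following properties.
\begin{itemize}
\item[(i)] Let $O$ be a cycle of $g$ of period $N$, with all heights at least $y>5$. Put $\tilde O=\{W:e^{2\pi iW}\in O\}$. Then $O'=\Pi(\tilde O)$ is a periodic orbit of $f$. Its period $N'$ satisfies $|N'/N-\ell|<\eta\ell$, and its return germ is conjugate to the inverse of the return germ of $O$. If $y\ge C_0\max(1,\ell)$, all heights on $O'$ are at least
\[
\hgt(\rho)+y/\ell-C_0\quad\text{if }\ell>1,\qquad (y-C_0)/\ell\quad\text{if }\ell<1.
\]
\item[(ii)] Let $\ell>1$, and let $\ell+s$ be real and irrational. Then $-\rho$ is a fixed point of $f$ with angle $1/(\ell+s)$. Every other cycle of $f$ is obtained as in \emph{(i)}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The set $\tilde O$ is one orbit of the group generated by $T$ and the unit translation. Take $W\in\tilde O\cap\Delta$. Then $T^NW=W+N'$ for an integer $N'$, and $|N'/N-\ell|<\eta\ell_*$. This relation generates the stabilizer of $W$, so $O'$ has period $N'$. Near $W$, the map $\Pi$ is holomorphic and $f^{N'}\circ\Pi=\Pi\circ(T^{-N}+N')$. The germ $T^{-N}+N'$ fixes $W$ and is a lift of $g^{-N}$.

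Every point of $O'$ is $\Pi(W)$ for some $W\in\tilde O\cap\Delta$, and $\im\Phi^{-1}(W)\ge y-\eta$. Proposition~\ref{modulus} in the Appendix gives $|L(W)|\le e^{C/\ell_*}e^{-2\pi y/\ell}\le1/2$ if $C_0$ is large. Applying $M$ gives the two bounds.

(ii) On a lower half-plane, $T$ is the translation by $\ell+s$ and $L$ is holomorphic. So $e^{-2\pi iW/(\ell+s)}$ is a conformal coordinate at $M(\infty)=-\rho$, in which $f$ is a rotation of the stated angle.

Let $O'$ be another cycle. The set $\Pi^{-1}(O')$ is one orbit of the group. It avoids $Q$ and is $1$-periodic, so it avoids the band $|\im W|\le5$. Since $T$ changes heights by less than $1$, it lies on one side of the band. Its points satisfy $T^jW=W+N'$ with $N'\geq1$, and so $j\ne0$. Below the band this contradicts the irrationality of $\ell+s$. Hence the set lies above the band and projects to a cycle of $g$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm5}.}
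Let $(s_n)$ be a real sequence with $|s_n|\le\eta/2$. By Lemma~\ref{contr} and the contraction principle, the equations
\[
u_n=\cI_{1/\alpha_n}(u_{n+1},s_n),\qquad\|u_n\|\le\eta/2,\qquad n\ge0,
\]
have a unique solution. The function $u_n$ depends only on $(s_j)_{j\ge n}$. Moreover $\|u_0-\tilde u_0\|\le\sup_n10^{-n-1}|s_n-\tilde s_n|$. Put $f_n=f_{\alpha_n,u_n}$, $\rho_n=A\sqrt{\alpha_n}$ and
\[
b_n=\hgt(\rho_n)=\tfrac1{4\pi}\log(1/\alpha_n)-\tfrac1{2\pi}\log A.
\]

We first select levels whose fixed points give small cycles. Given $y_0\ge C_0$, define
\[
y_{n+1}=(y_n-b_n+C_0)/\alpha_n\qquad\text{as long as }y_n>b_n.
\]
Then $y_{n+1}>C_0/\alpha_n$ and $\beta_ny_{n+1}=y_0-\sum_{j\le n}\beta_{j-1}(b_j-C_0)$. Since (B) fails and $\sum\beta_n<\infty$, the last expression tends to $-\infty$. So the recursion stops at some $m$ with $C_0\le y_m\le b_m$. In particular $\rho_m<1$ and $\alpha_m<1/4$. The index $m$ depends only on $\alpha$ and $y_0$, and it tends to infinity with $y_0$.

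Suppose all $1/\alpha_n+s_n$ are irrational. The fixed point $-\rho_m$ of $f_m$ has height at least $y_m$. By Lemma~\ref{cycles}(i) and downward induction, $f_n$ has a cycle of the same angle with all heights at least $y_n$, for each $n\le m$. Letting $y_0\to\infty$, we obtain levels $m_1<m_2<\ldots$, independent of $(s_n)$, and cycles $O_k$ of $f_0$ that tend to $0$. The angle of $O_k$ is $1/(1/\alpha_{m_k}+s_{m_k})$.

Choose pairwise disjoint Cantor sets
\[
\Theta_k\subset\{\theta\in(0,\tfrac12):|1/\theta-1/\alpha_{m_k}|\le\eta/2\}
\]
that contain no rational number and no number $\pm\alpha_n$ modulo $1$. For $x\in\prod\Theta_k$, put $s_{m_k}=1/x_k-1/\alpha_{m_k}$, and $s_n=0$ at the other levels. Let $f^x=f_0$. This is a continuous family, and the cycle $O_k$ of $f^x$ has angle $x_k$.

Every cycle of $f^x$ has angle $x_k$ or $\alpha_n$, for some $k$ or $n$. Indeed, by Lemma~\ref{cycles}(ii), a cycle of $f_n$ other than $\{-\rho_n\}$ comes from a cycle of $f_{n+1}$. Over two such steps the period is divided by at least $2(1-\eta)^2>3/2$. So the descent ends at some $-\rho_n$.

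Assume (i). Then $f_n=\tilde f_n$ for some $n$. Each $f_j$ is conjugate to a dual of $f_{j+1}$, so $n$ applications of Lemma~\ref{dual} give (ii). Clearly (ii) implies (iii).

Assume (iii). For large $k$, the conjugacy maps $O_k$ to a cycle of $f^{\tilde x}$. A topological conjugacy between germs of irrational rotations maps orbit closures, which are circles, to orbit closures. So it preserves the angle up to sign. By the choice of the sets $\Theta_k$, this forces $x_k=\tilde x_k$. \qed

\section{Proof of Theorems~\ref{thm1} to \ref{thm4}}\label{sec4}

\subsection{Proof of Theorem~\ref{thm1}}\label{sec41}
Trivially (ii) implies (iii). If (i) fails, Theorem~\ref{thm5} and Proposition~\ref{KL} show that no relation between analytic and topological conjugacy is classified by moduli. It remains to deduce (ii) from (i), which is classical.

Under (B) there is a single class \cite{Brj}. Let $\alpha=p/q$. The germs with $f^q=\id$ are linearizable and form one class. For the others, the number $k$ of attracting petals of $f^q$ is a complete topological invariant \cite{Cam}. The formal centralizer of $f^q$ is abelian and its elements tangent to the identity have no torsion. So $f$ is the only $q$-th root of $f^q$ in $\cG_\alpha$, and it suffices to classify $f^q$ analytically.

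By \cite{Eca,Vor}, see also \cite{Lor}, a complete invariant consists of $k$, the formal invariant, and the sequence $(c_j)$ of Fourier coefficients of the normalized horn maps. The sequence is defined up to $k$ relabellings and up to the changes $c_j\mapsto e^{2\pi in_jt}c_j$, where $t\in\C$ and the $n_j$ are fixed nonzero integers. These data are Borel, since Fatou coordinates are limits of iterates. If $(c_j)\neq0$, only finitely many equivalent sequences have first nonzero term equal to $1$. We choose the lexicographically least one. \qed

\subsection{Proof of Theorem~\ref{thm2}}\label{sec42}
Until Definition~\ref{list}, let $\alpha\in(0,1)$ be any irrational number and let $\|u\|<\eta$. Put $\xi(W)=\alpha+u(e^{2\pi iW})$, so that the lift of $f_{\alpha,u}$ is $G(W)=W+\xi(W)$.

\begin{definition}
A \emph{gate} for $(\alpha,u)$ is a holomorphic map
\[
\Gamma:\{|\re t|<10\}\to\{\im W>1\},\qquad\Gamma'=\xi\circ\Gamma,
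\]
such that $\im\Gamma(i\sigma)\to+\infty$ as $\sigma\to+\infty$. It is \emph{wide} if it extends to $|\re t|<20$ with values in $\im W>2$.
\end{definition}

The function $\xi\circ\Gamma$ has no zeros, and its logarithmic derivative is $\xi'\circ\Gamma=O(\eta)$. Hence $\Gamma(t+v)-\Gamma(t)=v\,\xi(\Gamma(t))(1+O(\eta))$ for $|v|\le2$ and $|\re t|<8$. By Rouch\'e's theorem there is a unique $T_\Gamma(t)$ within $1/2$ of $t+1$ such that $\Gamma(T_\Gamma(t))=G(\Gamma(t))$. The map $T_\Gamma$ is holomorphic, and on $|\re t|<7$ it is $O(\eta)$-close to $t+1$ together with its derivative.

Glue the two sides of the region between $i\R$ and $T_\Gamma(i\R)$ by $T_\Gamma$. The result is the space of $T_\Gamma$-orbits in $|\re t|<5$. Formula \eqref{Phi}, with $\ell=1$, shows that it is quasiconformally equivalent to $\C/\Z$, and so isomorphic to it. The isomorphism lifts to an injective holomorphic function $\Lambda_\Gamma$ with $\Lambda_\Gamma\circ T_\Gamma=\Lambda_\Gamma+1$. It is unique up to an additive constant, because the only automorphisms of $\C/\Z$ fixing both ends are translations.

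At the upper end, $\Gamma(t)=\alpha t+\mathrm{const}+o(1)$. So $\Lambda=\Lambda_\Gamma\circ\Gamma^{-1}$ is defined on a vertical half-strip, and $\Lambda\circ G=\Lambda+1$ extends it injectively to a cone. The dual germ given by Lemma~\ref{dual} is the \emph{horn germ} of $\Gamma$. It is well defined up to linear conjugacy, and it does not change under a small translation of $t$.

We also need renormalization. A rational $r\in(0,1]$ is \emph{admissible} for $(\alpha,u)$ if $\|u(r\,\cdot)\|<\eta\alpha$. The corresponding \emph{renormalization} of $u$ is $\cI_\alpha(u(r\,\cdot),0)$.

\begin{lemma}[A gate or a small loss]\label{dich}
Either $(\alpha,u)$ has a wide gate, or it has an admissible $r$ with $\hgt(r)\le\frac1\pi\log\log(e/\alpha)+C$.
\end{lemma}

\begin{proof}
Suppose first that $|\xi|\ge2\alpha$ on the circle $\im W=y$ of the cylinder $\C/\Z$, for some $y\ge30$. Near the upper end, $t=\int dW/\xi$ identifies the cylinder with an end of $\C/\alpha^{-1}\Z$. The trajectories of the field $i\xi$ that tend to this end are labelled by $a=\re t\in\R/\alpha^{-1}\Z$.

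The label is defined on an open set of points, and there $da=\re(dW/\xi)$. So the labels of the trajectories that meet the circle have measure at most $1/(2\alpha)$. Hence some trajectory stays above the circle for all positive and negative times. Since $|\xi|\le1.01$, the flow of $\xi$ from its points is defined for real times less than $20$ in absolute value, and stays in $\im W>2$. This gives a wide gate.

Otherwise, put $w(z)=1+u(z)/\alpha$ and $r_0=e^{-60\pi}$. Then $|w|\le2/\alpha$, and $\min_{|z|=r}|w|<2$ for all $r<r_0$. The Milloux--Schmidt inequality \cite[Chapter 6]{Hay} states that a subharmonic function on $\D$, bounded above by $m>0$ and with nonpositive infimum on every circle $|z|=r$, is at most $\frac{4m}\pi\arctan\sqrt{|z|}$. It gives
\[
\log|w(z)/2|\le\tfrac4\pi\sqrt{|z|/r_0}\,\log(1/\alpha).
\]
So $|w|\le2e$ on $|z|\le r_1=r_0/(4\log^2(e/\alpha))$. By the Schwarz lemma, every rational $r<\eta r_1/8$ is admissible.
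\end{proof}

Write $u_j\leadsto u$ if $u_j\to u$ in $\cB$ and the germ $f_{\alpha,u}$ is conjugated to $f_{\alpha,u_j}$ by holomorphic maps $h_j:\D\to\C$ that tend uniformly to the identity.

\begin{lemma}[Stability]\label{stab}
Let $u_j\leadsto u$.
\begin{itemize}
\item[(i)] If $r$ is admissible for $u$, it is admissible for $u_j$ when $j$ is large, and the renormalizations of $u_j$ and $u$ are again related by $\leadsto$.
\item[(ii)] If $u$ has a wide gate $\Gamma$, then for large $j$, $u_j$ has a gate $\Gamma_j$ with the same horn germ and with $\Gamma_j(0)\in\mathbb Q+i\mathbb Q$.
\end{itemize}
\end{lemma}

\begin{proof}
The maps $h_j$ have lifts $H_j$ that tend uniformly to the identity, with $H_j\circ G=G_j\circ H_j$ on $\im W>1$.

(i) Admissibility is an open condition and rescaling preserves $\leadsto$, so assume $r=1$. The renormalizations converge by Lemma~\ref{contr}. Here $\ell=\alpha<1$, so $Q$ contains $\Delta\cap\{|\im W|\le5\}$. Hence every $z$ with $0<|z|<2$ is $\Pi(W)$ for some $W\in\Delta$ with $\im W>5$. Put $k_j(z)=\Pi_j(H_j(W))$.

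The values agree on the two sides of $\Delta$. So $k_j$ is holomorphic, and it extends by $k_j(0)=0$. It conjugates the renormalized germs, because $H_j$ commutes with the unit translation. It tends to the identity on $|z|=3/2$, and hence on $\D$.

(ii) Put $J=\int_0^1(1-\sigma)H_j''(W+\sigma\xi)\,d\sigma$. Then $\xi_j\circ H_j=H_j(W+\xi)-H_j(W)=\xi\,(H_j'+\xi J)$, so
\[
H_j^*\Big(\frac{dW}{\xi_j}\Big)-\frac{dW}{\xi}=-\frac{J\,dW}{H_j'+\xi J}.
\]
On $\im W>1$ the right side has no poles, is $1$-periodic, and is $O(\|h_j-\id\|e^{-2\pi\im W})$. It therefore has a periodic primitive $\omega_j$ that tends uniformly to $0$.

The map $\theta_j(t)=t+\omega_j(\Gamma(t))$ is uniformly close to the identity, so it has an inverse on $|\re t|<19$. Put $\Gamma_j=H_j\circ\Gamma\circ\theta_j^{-1}$. Then $\Gamma_j^*(dW/\xi_j)=dt$, so $\Gamma_j$ is a gate. By the uniqueness of $T_{\Gamma_j}$, we have $\theta_j\circ T_\Gamma=T_{\Gamma_j}\circ\theta_j$. Thus $\theta_j$ induces an isomorphism of the two cylinders, and $\Lambda_j\circ H_j=\Lambda+\mathrm{const}$ at the upper end. Since $H_j$ commutes with the unit translation, the horn germs are linearly conjugate. A small translation of $t$ makes $\Gamma_j(0)$ rational.
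\end{proof}

\begin{definition}\label{list}
Let $g\in\cG_\alpha$, with $\alpha$ irrational. A \emph{tower} of length $n\geq 0$ for $g$ consists of:
\begin{itemize}
\item[(i)] a polynomial $P$ with coefficients in $\mathbb Q+i\mathbb Q$, $P(0)=0\ne P'(0)$, such that the germ $P^{-1}\circ g\circ P$ is $f_{\alpha_0,u_0}$ with $\|u_0\|<\eta$;
\item[(ii)] numbers $r_0,\ldots,r_{n-1}$, where $r_j$ is admissible for $(\alpha_j,u_j)$ and $u_{j+1}$ is the corresponding renormalization.
\end{itemize}
The set $\cH(g)$ consists of all pairs $(n,[\varphi])$, where $\varphi$ is the horn germ of a gate $\Gamma$ for $(\alpha_n,u_n)$ in some tower, with $\Gamma(0)\in\mathbb Q+i\mathbb Q$.
\end{definition}

A gate is determined by $\Gamma(0)$, so $\cH(g)$ is countable.

\medskip
\noindent\emph{Proof of Theorem~\ref{thm2}.}
If $\cH(f)$ and $\cH(g)$ share a pair $(n,[\varphi])$, then $n+1$ applications of Lemma~\ref{dual} show that $f$ and $g$ are conjugate.

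Next we show that, for nonlinearizable $f$, every tower of length $0$ extends to one that ends with a wide gate. Otherwise Lemma~\ref{dich} gives an infinite tower with $\hgt(r_n)\le\frac1\pi\log\log(e/\alpha_n)+C$. By (P), the numbers
\[
y_n=\sum_{j\ge n}\frac{\beta_{j-1}}{\beta_{n-1}}\big(\hgt(r_j)+C_0\big)
\]
are finite. They satisfy $y_n=\hgt(r_n)+C_0+\alpha_ny_{n+1}$. By Proposition~\ref{PM}, $f_{\alpha_0,u_0}$ has a cycle with all heights at least $y_0$. By Lemma~\ref{cycles}(i) and induction, each $f_{\alpha_n,u_n}$ has a cycle with all heights at least $y_n$. At step $n$ the period is multiplied by at most $(1+\eta)\alpha_n$. So the periods tend to $0$, which is absurd. In particular $\cH(f)\ne\emptyset$.

Now let $h\circ f=g\circ h$. Choose a small rational $r$ such that $f(rz)/r=f_{\alpha_0,u_0}$ with $\|u_0\|<\eta$, and such that $f(rz)$ and $h(rz)$ are univalent on $|z|<4$. Extend this tower to one that ends with a wide gate. Its horn germ gives an element of $\cH(f)$.

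Approximate $h(rz)$ on $|z|\le3$ by polynomials $P_j$ with coefficients in $\mathbb Q+i\mathbb Q$ and $P_j(0)=0$. Then $P_j^{-1}\circ g\circ P_j=f_{\alpha_0,u_{0,j}}$ with $u_{0,j}\leadsto u_0$, the conjugacies being $P_j^{-1}(h(rz))$. By Lemma~\ref{stab}, for large $j$ the same numbers $r_0,\ldots,r_{n-1}$ form a tower for $g$, with a gate that has the same horn germ. So $\cH(f)\cap\cH(g)\ne\emptyset$.

It remains to check measurability. Fix $P$, the numbers $r_j$ and the point $\Gamma(0)$. The tower is continuous in $u_0$. The gate, the function $\Lambda_\Gamma$ normalized by $\Lambda_\Gamma(0)=0$, and the horn germ are uniquely determined by Borel conditions. By the Lusin--Souslin theorem \cite[15.1]{Kec}, they exist on a Borel set of germs and are Borel there. We normalize the Taylor coefficients of $\varphi$ under linear conjugacy as in Subsection~\ref{sec41}. An undefined entry of the list is replaced by the first defined one. The linearizable germs form a Borel set, and we give them a constant list with a separate label. \qed

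\subsection{Proof of Theorem~\ref{thm3}}

\begin{lemma}[A family with small classes]\label{family}
Let $\alpha$ satisfy \emph{(L)}. There are numbers $\delta_j>0$ and germs $f^y\in\cG_\alpha$, $y\in[0,1]^\N$, with coefficients continuous in $y$, such that:
\begin{itemize}
\item[(i)] if $|y_j-y_j'|\le\delta_j$ for all $j$, then $f^y$ and $f^{y'}$ are analytically conjugate;
\item[(ii)] for each germ $f$, the set of $y$ with $f^y$ analytically conjugate to $f$ is meager.
\end{itemize}
\end{lemma}

\begin{proof}
We choose convergents $P_j/Q_j$ of $\alpha$ inductively, with $Q_j$ increasing. For $t\in[0,1]$ put
\[
e_j^t(w)=\int_0^w\exp\big(t(Q_j+1)j^{Q_j}v^{Q_j}\big)\,dv=w+t\,j^{Q_j}w^{Q_j+1}+\ldots.
\]
This entire function has no critical points and commutes with $R_{P_j/Q_j}$. Let $X_0^y=\id$ and $X_j^y=e_j^{y_j}\circ X_{j-1}^y$. We construct holomorphic maps $f_j^y$ on $\D$, fixing $0$, with $f_0^y=R_\alpha$ and
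\[
X_j^y\circ f_j^y=R_\alpha\circ X_j^y,\qquad|f_j^y-f_{j-1}^y|\le2^{-j}.
\]

Suppose step $j-1$ is done. Let $M\ge2$ bound $|X_{j-1}^y|$ and $1/|(X_{j-1}^y)'|$ on $|z|\le4$, for all $y$. If we take $Q_j=q_n$, then $B=M\exp((q_n+1)(jM)^{q_n})$ is such a bound for both $X_{j-1}^y$ and $X_j^y$. Since $\log\log B=O(q_n)$ as $n\to\infty$, condition (L) gives arbitrarily large $n$ with
\[
|e^{2\pi i\alpha}-e^{2\pi ip_n/q_n}|\le2\pi/q_{n+1}\le c\,2^{-j-3}B^{-4},
\]
where $c$ is the constant of Proposition~\ref{lift}. Fix such an $n$. That proposition gives $\phi$ within $2^{-j-1}$ of $f_{j-1}^y$, with $X_{j-1}^y\circ\phi=R_{P_j/Q_j}\circ X_{j-1}^y$. By the commutation, also $X_j^y\circ\phi=R_{P_j/Q_j}\circ X_j^y$. A second application gives $f_j^y$ within $2^{-j-1}$ of $\phi$.

Let $f^y=\lim f_j^y$, and let $\hat X^y$ be the limit of the $X_j^y$ as formal series. Then $\hat X^y\circ f^y=R_\alpha\circ\hat X^y$. So each coefficient of $f^y$ is a polynomial in finitely many $y_j$.

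(i) With the constants of step $j$, choose $\delta_j$ so that $|e_j^t-e_j^{t'}|\le c\,2^{-j-2}B^{-3}$ on $|w|\le M$ whenever $|t-t'|\le\delta_j$. Proposition~\ref{lift} gives $k_j$ on $|z|<2$, fixing $0$, with
\[
X_j^{y'}\circ k_j=e_j^{y_j}\circ X_{j-1}^{y'},\qquad|k_j-\id|\le2^{-j}.
\]
By induction, $h_j=k_j\circ\cdots\circ k_1$ satisfies $X_j^{y'}\circ h_j=X_j^y$. The $h_j$ converge on $\D$ to a map $h$ with $\hat X^{y'}\circ h=\hat X^y$. It conjugates $f^y$ to $f^{y'}$.

(ii) Let $\cK_l$ be the compact set of germs $\sum_{n\geq1} c_nz^n$ with $|c_n|\le l^n$ and $|c_1|\ge1/l$. The set $Y_l$ of those $y$ for which an element of $\cK_l$ conjugates $f$ to $f^y$ is closed. It suffices to show that it has empty interior.

Otherwise $Y_l$ contains all sequences that begin with some fixed $a\in[0,1]^m$. Let $y=(a,0,0,\ldots)$, and let $y'$ differ from $y$ only in having $y_j'=1$, for one $j>m$. Then $\hat X^y=X$ and $\hat X^{y'}=e_j^1\circ X$, where $X=X_m^y$ does not depend on $j$. We have $h\circ f^{y'}=f^y\circ h$ for some $h\in\cK_{l'}$, where $l'$ depends only on $l$. The series $\hat X^y\circ h\circ(\hat X^{y'})^{-1}$ commutes with $R_\alpha$, so it is linear. Hence
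\[
e_j^1=h'(0)^{-1}\,X\circ h\circ X^{-1}.
\]
The right side is holomorphic and bounded on a disc, uniformly in $j$. The left side has the coefficient $j^{Q_j}$ in degree $Q_j+1$. For large $j$ this contradicts Cauchy's estimate.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm3}.}
Suppose that maps $I_k$ classify analytic conjugacy by lists. By Lemma~\ref{family}(i) and Proposition~\ref{baire}, some map $y\mapsto I_k(f^y)$ is constant on a nonmeager set. The corresponding germs are all conjugate, contrary to Lemma~\ref{family}(ii). \qed

\subsection{Proof of Theorem~\ref{thm4}}
For $b\in\C\{x,y\}$ put
\[
V_b=x\partial_x+\gamma y\,(1+xy\,b(x,y))\,\partial_y.
\]
Let $F_b$ be the time-one map of $xV_b$. It has the form required in (i). The holonomy of $V_b$ along the $x$-axis belongs to $\cG_\gamma$. We use two known facts.
\begin{itemize}
\item Every germ in $\cG_\gamma$ is analytically conjugate to the holonomy of some $V_b$ \cite{PMY}.
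\item If the holonomies of $V_b$ and $V_{\tilde b}$ are analytically conjugate, then the two foliations are equivalent by a germ of biholomorphism $(x,y)\mapsto(x,\phi(x,y))$ \cite{MM}, see also \cite{Lor}.
\end{itemize}

An equivalence of this form preserves the $x$-components. So it maps $V_b$ to $V_{\tilde b}$, and it conjugates $F_b$ to $F_{\tilde b}$. Conversely, a conjugacy from $F_b$ to $F_{\tilde b}$ maps $xV_b$ to $xV_{\tilde b}$, because the formal infinitesimal generator is unique. It is therefore an orbital equivalence of $V_b$ and $V_{\tilde b}$. An orbital equivalence preserves each of the two separatrices, since $\gamma\ne1/\gamma$, and so it conjugates the holonomies. Thus both relations coincide, on this family, with conjugacy of the holonomies.

Spaces of germs are countable unions of compact sets defined by bounds on the coefficients. On each such set of $b$, the holonomy on a fixed small transversal is continuous. Hence the set of pairs $(f,b)$ such that $f$ is conjugate to the holonomy of $V_b$ is $\sigma$-compact. By the Arsenin--Kunugui theorem \cite[18.18]{Kec}, it contains the graph of a Borel map $f\mapsto b(f)$ on $\cG_\gamma$. Composing with this map, a classification of either relation gives a classification of the same type for $\cG_\gamma$. Theorems~\ref{thm1} and \ref{thm3} finish the proof. \qed

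\begin{remark}
All the germs $F_b$ lie in one formal class. Indeed, since $\gamma$ is irrational, $V_b$ is formally linearizable by a change of variables that preserves $x$.
\end{remark}

\section{Perspectives}\label{sec5}

\subsection{The remaining rotation numbers}
Theorem~\ref{thm1} covers every $\alpha$. Theorems~\ref{thm2} and \ref{thm3} leave a gap: we do not know whether lists suffice when $q_n^{-1}\log\log q_{n+1}$ is bounded but not summable. We also do not know whether topological conjugacy is classified by lists for any $\alpha$ that fails (B). The germs $F_b$ have a curve of fixed points, and it would be interesting to prove Theorem~\ref{thm4}(i) for isolated fixed points.

\subsection{Reading horn germs from orbits}
By Theorem~\ref{thm1}, when (B) fails no numerical fractal properties can correspond bijectively to the analytic classes. Under (P), Theorem~\ref{thm2} identifies data that do decide conjugacy. One may ask whether the horn germs can be read from the $\varepsilon$-neighborhoods of orbits near the fixed point, as was done for real parabolic germs in \cite{KMRR}.

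\section{Appendix}\label{sec6}

\begin{proposition}\label{modulus}
The map $\psi$ of Section~\ref{sec3} satisfies $|\psi(\zeta)|\le e^{C/\ell_*}|\zeta|$ whenever $|\zeta|\le e^{-C/\ell_*}$.
\end{proposition}

\begin{proof}
Let $|\zeta|=e^{-2\pi y/\ell}$. The annulus between the circles of radii $|\zeta|$ and $1$ is the rectangle $S\cap\{0<\im W<y\}$ with its vertical sides glued. The dilatation $K$ of $\Phi$ equals $1$ outside a vertical strip of width $\ell_*/2$, and $K-1\le Ce^{-2\pi\im W}$ for $\im W>0$. Hence $\iint(K-1)\le C\ell_*$ over the rectangle.

The constant metric $1/y$ is admissible for the curves that join the two boundary circles. So the image of the annulus under $\psi$ has modulus
\[
m\ge\frac{y^2}{y\ell+C\ell_*}\ge\frac y\ell-\frac C{\ell_*}.
\]
This image separates $\{0,\psi(\zeta)\}$ from $\{1,\infty\}$. Teichm\"uller's inequality \cite[Chapter III]{Ahl} gives $e^{2\pi m}\le16\,(1+1/|\psi(\zeta)|)$, and the claim follows.
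\end{proof}

\begin{proposition}\label{lift}
There is $c\in(0,1)$ with the following property. Let $B\geq1$, and let $X$ be holomorphic on $|z|<4$ with $|X|\le B$ and $|X'|\ge1/B$. Let $\phi,Y$ be holomorphic on an open set, with $|\phi|<3$ and $|Y-X\circ\phi|\le\varepsilon\le cB^{-3}$. Then there is a holomorphic $\tilde\phi$ with $X\circ\tilde\phi=Y$ and $|\tilde\phi-\phi|\le3B\varepsilon$. It agrees with $\phi$ at the points where $Y=X\circ\phi$.
\end{proposition}

\begin{proof}
We have $|X''|\le CB$ on $|z|\le7/2$. So for small $c$, if $|a|<3$ and $|z-a|\le3B\varepsilon$, then $|X'(z)-X'(a)|\le|X'(a)|/2$. By Rouch\'e's theorem, $X$ takes each value within $\varepsilon$ of $X(a)$ exactly once in this disc. Take $a=\phi(z)$. The resulting solution $\tilde\phi$ is holomorphic by the implicit function theorem.
\end{proof}

\begin{proposition}\label{baire}
Let $\delta_j>0$, and let $I_k:[0,1]^\N\to\R^\N$ be Borel maps. Suppose that whenever $|y_j-y_j'|\le\delta_j$ for all $j$, we have $I_k(y)=I_l(y')$ for some $k,l$. Then some $I_k$ is constant on a nonmeager set.
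\end{proposition}

\begin{proof}
We work in the dense $G_\delta$ set $(0,1)^\N$. Let $D_j=\{(t,t')\in(0,1)^2:|t-t'|<\delta_j\}$. By Baire's theorem there are $k,l$ such that $I_k(y)=I_l(y')$ holds on a comeager subset of an open set
\[
O=\prod_{j\le m}(U_j\times U_j')\times\prod_{j>m}D_j\ \subset\ \prod_jD_j,
\]
where $U_j,U_j'$ are open intervals. Put $U=\prod_{j\le m}U_j\times\prod_{j>m}(0,1)$. The map $I_k$ is continuous on a comeager set $E\subset U$ \cite[8.38]{Kec}.

For even $N$, consider the chains $(y^0,\ldots,y^N)$ with $(y^i,y^{i\pm1})\in O$ for all even $i$. They form a Polish space, which is a product of open subsets of $(0,1)^{N+1}$. The maps that send a chain to one of these pairs, or to an endpoint, are continuous and open. So they pull comeager sets back to comeager sets. Hence a generic chain has $y^0,y^N\in E$ and $I_k(y^0)=I_k(y^N)$.

Let $V,V'$ be nonempty basic open subsets of $U$. They restrict only finitely many coordinates, so for large $N$ the chains from $V$ to $V'$ form a nonempty open set. Thus $I_k$ takes a common value on $V\cap E$ and $V'\cap E$. By continuity, $I_k$ is constant on $E$.
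\end{proof}

\end{document}
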